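\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cd}{\,\cdot\,}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pf}[1]{\medskip\noindent{\em Proof of #1:}}

\begin{document}

\title[Blow-up for defocusing, energy critical wave equations]
{Blow-up for defocusing, energy critical, nonrelativistic wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The aim of this article is to show that smooth solutions of defocusing, energy critical systems of wave equations in three dimensions can blow up in finite time when the components have different light cones. The coefficients are constant, the conserved energy is positive, and the cones may be arbitrarily close to one another. The global regularity theorem of Struwe and Grillakis therefore depends on more than positivity and scaling, and it can fail when Lorentz invariance is given up.

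Fix positive definite symmetric $3\times3$ matrices $A_0,\dots,A_D$, and set
$$\Box_I=\partial_t^2-\sum_{j,k=1}^3A_I^{jk}\partial_j\partial_k .$$
For $u=(u^0,\dots,u^D)\in\R^{n_0}\times\dots\times\R^{n_D}=\R^N$ we study the system
\begin{equation}\label{system}
\Box_Iu^I+\nabla_{u^I}V(u)=0,\qquad I=0,\dots,D.
\end{equation}
The choice $A_I=c_I^2\Id$ gives the usual multiple speed d'Alembertian, and general $A_I$ arise in anisotropic media.

Let us first state the conditions on the nonlinearity. We call $V\in C^\infty(\R^N)$ a {\em defocusing critical potential} if
\begin{equation}\label{pot}
\begin{gathered}
C^{-1}|u|^6\le V(u)\le C|u|^6,\qquad u\cdot\nabla V(u)\ge5V(u),\\
V(ru)=r^6V(u)\quad\text{for } r\ge1,\ |u|\ge1.
\end{gathered}
\end{equation}
The model is $V=|u|^6/6$. Homogeneity is imposed only outside of the unit ball so that $V$ can be smooth at the origin. Solutions of \eqref{system} conserve the coercive energy
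\begin{equation}\label{energy}
\int_{\R^3}\Bigl(\frac12|\partial_tu|^2+\frac12\sum_{I,j,k}A_I^{jk}\partial_ju^I\cdot\partial_ku^I+V(u)\Bigr)\,dx.
\end{equation}

If all of the $A_I$ coincide, smooth data of any size give a global smooth solution. For the scalar equation this is due to Struwe \cite{St} in the radial case and to Grillakis \cite{Gr} in general. See also Shatah-Struwe \cite{SS}, and see the introduction of Tao \cite{T} for systems with potentials as above. We prove the following.

\begin{theorem}\label{thm1}
Fix $0<\delta<1$, and let
\begin{equation}\label{example}
\Box_0=\partial_t^2-\Delta,\qquad \Box_I=\partial_t^2-\Delta+\delta\,\partial_I^2,\quad I=1,2,3.
\end{equation}
Then there are a defocusing critical potential $V$ on $\R^{206}$, constants $T,c>0$, and a solution $u\in C^\infty([0,T)\times\R^3)$ of \eqref{system} so that
$$u(t,x)=0\ \text{ for } |x|\ge T-t,\qquad \|u(t,\cd)\|_\infty\ge c\,e^{c/(T-t)}.$$
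The same system has nonzero smooth traveling waves of finite energy.
\end{theorem}

In particular, the Cauchy data are in $C_0^\infty$, and all of the energy collapses into one point at time $T$.

Theorem \ref{thm1} is a case of a general criterion, for which we next describe our assumptions on the light cones. Given a velocity $w\in\R^3$, put
$$B_I=A_I-ww^T.$$
We ask that $w$ be slower than the first family of waves, that is,
\begin{equation}\label{H1}
B_0\text{ is positive definite}.
\end{equation}
The main assumption is that
\begin{equation}\label{H2}
\sum_{I=0}^DB_Ih_I=-\Id\quad\text{for some positive definite symmetric matrices } h_I.
\end{equation}
Lastly, we require the nondegeneracy condition that, as the $h_I$ range over all symmetric matrices,
\begin{equation}\label{H3}
(h_0,\dots,h_D)\mapsto\Bigl(\sum_IB_Ih_I,\ \sum_Ih_Iw\Bigr)\quad\text{is onto }\R^{3\times3}\times\R^3.
\end{equation}
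Together, these are open conditions on $A_0,\dots,A_D$ and $w$.

\begin{theorem}\label{thm2}
Suppose that \eqref{H1}-\eqref{H3} hold for some $w$, and let $n_0=101$ and $n_I=35$ for $I\ge1$. Then there are a defocusing critical potential $V$, constants $T,\kappa>0$, and a smooth function $\cQ:\R^3\to\R^N$ with $\cQ(0)\ne0$ and $|\nabla^l\cQ(y)|\le C_l\langle y\rangle^{-2-l}$, so that the following hold.
\begin{enumerate}
\item[$(i.)$] For every sufficiently small $\mu>0$, $\mu^{-1/2}\cQ((x-wt)/\mu)$ solves \eqref{system}.
\item[$(ii.)$] There is a solution $u\in C^\infty([-T,0)\times\R^3)$ of \eqref{system} which is supported in the backward light cone of $\Box_0$ with vertex at the origin and which satisfies
\begin{equation}\label{bubble}
\lim_{t\to0^-}\mu(t)^{1/2}u\bigl(t,wt+\mu(t)y\bigr)=\cQ(y),\qquad \mu(t)=e^{-\kappa/|t|},
\end{equation}
locally uniformly in $y$.
\end{enumerate}
\end{theorem}

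The next result shows that \eqref{H2} is, up to the passage from definite to semidefinite matrices, necessary for a traveling wave to exist. It also shows that all three conditions hold whenever three light cones cross transversally inside of a fourth. We write $q_I(x)=x\cdot A_I^{-1}x$, so that the light cone of $\Box_I$ is $\{q_I(x)=t^2\}$.

\begin{proposition}\label{prop1}
$(i.)$ Let $V$ be smooth and positive on $\R^N\backslash\{0\}$ and homogeneous of degree six. If \eqref{system} has a nonzero $C^2$ solution $\cQ(x-wt)$ with $\nabla\cQ\in L^2$ and $\cQ\in L^6$, then $\sum B_Ih_I=-\Id$ for some positive semidefinite $h_I$.

$(ii.)$ Suppose that $q_0(w_*)<1$, that $q_1(w_*)=q_2(w_*)=q_3(w_*)=1$, and that the vectors $A_I^{-1}w_*$, $I=1,2,3$, are linearly independent. Then \eqref{H1}-\eqref{H3} hold with $w=(1+\varepsilon)^{1/2}w_*$ for all small $\varepsilon>0$.
\end{proposition}

The quintic power is the lowest for which Theorem \ref{thm1} can hold. Indeed, the proof of global existence for subcritical powers uses only the conservation of energy and Strichartz estimates for one component at a time, and so it applies to all $A_I$. Since our solution may be started when its support is as small as we like, a translate of it also solves the Dirichlet problem exterior to any compact obstacle. Reversing time and extending by zero gives a nontrivial weak solution of bounded energy with vanishing Cauchy data.

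We should also say what is not proved. The potential is constructed together with the solution. It depends on the $A_I$, and it is not a polynomial. We make no claim about stability, and the number of components is far from optimal. The isotropic case $A_I=c_I^2\Id$ is not covered, and there the mechanism is absent: if $e\perp w$, then $e\cdot\sum B_Ih_Ie=\sum c_I^2\,e\cdot h_Ie\ge0$, so Proposition \ref{prop1} rules out traveling waves.

For small data, much of the relativistic theory is known to persist without Lorentz invariance. Global existence for multiple speed systems under a null condition was shown by Sideris-Tu \cite{ST} and Kubota-Yokoyama \cite{KY}, among others. Metcalfe-Nakamura-Sogge \cite{MNS}, whose paper prompted this one, allowed obstacles and arbitrary higher order terms. The latter include terms without derivatives, such as $\nabla V(u)$, which had classically been handled using the Lorentz rotations. Small solutions of anisotropic systems were studied by Anderson \cite{A} and Klainerman-Wang \cite{KW}.

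For large data and a single light cone, global regularity at the critical power is also robust. It holds outside of convex obstacles by Smith-Sogge \cite{SmS}, in general domains by Burq-Lebeau-Planchon \cite{BLP}, and for variable coefficients by Ibrahim-Majdoub \cite{IM} and Zhou-Lai \cite{ZL}. As far as we know, all earlier examples of blow-up from smooth data for defocusing semilinear wave equations are energy supercritical. The first was the system of Tao \cite{T}. Real scalar examples in higher dimensions were recently found by Cadiot-Ionescu-Palasek \cite{CIP} and Shao-Wei-Zhang \cite{SWZ}. The singularity in \eqref{bubble} instead carries a fixed amount of energy in a shrinking soliton. It resembles those built for the {\em focusing} critical equation by Krieger-Schlag-Tataru \cite{KST}.

The mechanism is as follows. In the frame moving with velocity $w$, an oscillation of $u^I$ with wave vector $\xi$ contributes $B_I\xi\xi^T$ to the flux of momentum. Condition \eqref{H2} says that a mixture of oscillations can exert a negative pressure in all directions. This pressure balances the repulsion from $V$.

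From Tao \cite{T} we take the strategy of choosing first the inner products of the solution and its derivatives, then the solution by an isometric embedding argument, and the potential last. For the embedding we use the oscillations of Nash \cite{N} and the perturbation method of G\"unther \cite{Gu}. The solutions in \cite{T} are discretely self-similar and do not vanish on the backward light cone, which at the critical power would require an infinite flux of energy. The main new difficulty is thus to construct a bubble that is much smaller than the cone. Away from the bubble the nonlinearity is too weak to steer the solution, and there we solve a fixed wave equation by pointwise estimates. Inside of it, we must satisfy conservation laws that degenerate at the blow-up time. The exponential rate in \eqref{bubble} makes the rescaled solution smooth up to that time, and this is what allows $V$ to be smooth and homogeneous.

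The remaining sections are arranged in this way. In Section 2 we prove Proposition \ref{prop1}, deduce Theorem \ref{thm1} from Theorem \ref{thm2}, and introduce rescaled variables. Section 3 constructs the solution away from the core of the bubble. Section 4 treats the conservation laws, and Section 5 fills in the core. In Section 6 we define $V$ and prove Theorem \ref{thm2}.

\section{Preliminary reductions}

Greek indices run from $0$ to $3$, with $0$ denoting time, and the indices $j,k,l$ run from $1$ to $3$. These are summed when repeated. We write $\B_r=\{y\in\R^3:|y|<r\}$.

\subsection{The conditions on the light cones}
We begin with the algebraic part of the argument.

\pf{Proposition \ref{prop1}} For $(i.)$, we have $B_I^{jk}\partial_j\partial_k\cQ^I=\nabla_{u^I}V(\cQ)$. Let $b=\sum_IB_I^{jk}\partial_j\cQ^I\cdot\partial_k\cQ^I$. Pairing the equation with $\cQ$ gives $\int b=-6\int V(\cQ)$. The tensor
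$$\sum_IB_I^{jk}\partial_k\cQ^I\cdot\partial_l\cQ^I-\delta^j_l\bigl(\tfrac12b+V(\cQ)\bigr)$$
is integrable and divergence free, so its integral vanishes. Thus $\sum B_Ih_I=-\Id$ with $(h_I)_{kl}=\int\partial_k\cQ^I\cdot\partial_l\cQ^I\big/\bigl(2\int V(\cQ)\bigr)$.

For $(ii.)$, note that \eqref{H1} is equivalent to $q_0(w)<1$. Let $\nu_I=A_I^{-1}w_*$ for $I=1,2,3$, and let $\nu_I^*$ be the dual basis. Given $v_1,v_2,v_3\in\R^3$, set
$$\xi_I=(1+\varepsilon)(\nu_I\cdot v_I)\nu_I-\varepsilon A_I^{-1}v_I.$$
Since $w_*\cdot\nu_I=1$, we have $B_I\xi_I=-\varepsilon v_I$. When $\varepsilon=0$, the map $(v_I)\mapsto\sum v_I\xi_I^T$ sends $(\nu_I^*)$ to $\Id$. Its differential at this point,
$$(\dot v_I)\mapsto\sum_{I=1}^3\bigl(\dot v_I+(\nu_I\cdot\dot v_I)\nu_I^*\bigr)\nu_I^T,$$
is invertible. For small $\varepsilon,\sigma>0$ we can therefore solve $\sum_{I=1}^3v_I\xi_I^T=\Id+\sigma\sum_{I=0}^DB_I$. Then \eqref{H2} holds with $h_I=\sigma\Id+\varepsilon^{-1}\xi_I\xi_I^T$ for $I=1,2,3$ and $h_I=\sigma\Id$ otherwise.

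It is enough to check \eqref{H3} at $w=w_*$. If it fails, there are a matrix $Y$ and a vector $a$, not both zero, with
\begin{equation}\label{annih}
\xi\cdot YB_I\xi+(a\cdot\xi)(w_*\cdot\xi)=0\quad\text{for all }\xi\text{ and }I.
\end{equation}
For $I=1,2,3$ the kernel of $B_I$ is spanned by $\nu_I$. Taking $\xi=\nu_I$ gives $a\cdot\nu_I=0$, and so $a=0$. Hence $YB_I+B_IY^T=0$. Applying this to $\nu_I$ shows that $Y^T\nu_I=c_I\nu_I$ for some $c_I$. Now \eqref{annih} for $B_0$ gives $c_I\,\nu_I\cdot B_0\nu_I=0$. Thus $Y=0$, a contradiction. \qed

\medskip
For \eqref{example} we have $q_I(x)=|x|^2+\delta'x_I^2$, $I=1,2,3$, where $\delta'=\delta/(1-\delta)$. The point $w_*=(3+\delta')^{-1/2}(1,1,1)$ satisfies the hypotheses of part $(ii.)$, as the vectors $(1,1,1)+\delta'e_I$ are independent. Theorem \ref{thm1} thus follows from Theorem \ref{thm2} after decreasing $T$ and translating time. From now on we assume \eqref{H1}-\eqref{H3}.

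\subsection{The rest frame}
A linear change of variables $x\to Px$ replaces $w$ by $Pw$ and $B_I$ by $PB_IP^T$. Replacing $h_I$ by $(P^T)^{-1}h_IP^{-1}$, we see that it preserves \eqref{H1}-\eqref{H3}. We may therefore assume that $B_0=\Id$. We rename the original coordinates $(\tilde t,\tilde x)$ and set
\begin{equation}\label{rest}
x=\tilde x-w\tilde t,\qquad t=(\tilde t-w\cdot x)/\kappa,\qquad\kappa=(1+|w|^2)^{1/2}.
\end{equation}
Then \eqref{system} becomes
\begin{equation}\label{restsys}
g_I^{\alpha\beta}\partial_\alpha\partial_\beta u^I=\nabla_{u^I}V(u)
\end{equation}
with constant coefficients, where
\begin{equation}\label{gI}
g_I^{jk}=B_I^{jk},\qquad \kappa g_I^{0k}=(w-B_Iw)_k,\qquad g_0^{\alpha\beta}\partial_\alpha\partial_\beta=\Delta-\partial_t^2.
\end{equation}

\begin{lemma}\label{onto}
The linear map that takes symmetric $4\times4$ matrices $h^0,\dots,h^D$ to the sixteen numbers
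$$p_\nu=\sum_Ig_I^{0k}h^I_{k\nu},\qquad s^j_\nu=\sum_Ig_I^{jk}h^I_{k\nu}$$
is onto.
\end{lemma}

\pf{Lemma \ref{onto}} By \eqref{gI}, $\kappa p_l+w_js^j_l=\sum_Iw_kh^I_{kl}$. So \eqref{H3} lets us prescribe $p_l$ and $s^j_l$ using the entries $h^I_{kl}$. The entries $h^0_{k0}$ let us prescribe $s^j_0$ without changing $p_0$. It remains to see that some $g_I^{0k}$ is nonzero. Otherwise $B_Iw=w$ for all $I$, and \eqref{H2} gives $-|w|^2=\sum w\cdot h_Iw\ge0$. Then $w=0$, and $\sum B_Ih_I=\sum A_Ih_I$ has positive trace, which contradicts \eqref{H2}. \qed

\subsection{Rescaled variables}
Let
$$\lambda(t)=e^{1/t}\ \text{ for } t<0,\qquad\lambda(t)=0\ \text{ for }t\ge0.$$
This function is smooth and nonincreasing, and $\lambda'=-t^{-2}\lambda$. A smooth function of $(t,y)$ that vanishes for $t\ge0$ will be called {\em flat}. Flat functions remain flat when they are divided by powers of $t$.

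For $t<0$ we look for a solution of the form
\begin{equation}\label{ansatz}
u(t,x)=\lambda^{-1/2}U(t,y),\qquad y=x/\lambda(t).
\end{equation}
In the variables $(t,y)$, put
$$\Lambda=y^j\partial_j+\tfrac12,\qquad X_0=\lambda\partial_t-\lambda'y^j\partial_j,\qquad X_j=\partial_j,\qquad\cD=\lambda\partial_t-\lambda'\Lambda.$$
The left side of \eqref{restsys} is then $\lambda^{-5/2}\cL_IU^I$, where
\begin{equation}\label{LI}
\cL_I=g_I^{00}(\cD-\lambda')\cD+2g_I^{0j}\partial_j\cD+B_I^{jk}\partial_j\partial_k.
\end{equation}
The coefficients of $\cL_I$ are smooth on all of $\R\times\R^3$, and $\cL_I=B_I^{jk}\partial_j\partial_k$ for $t\ge0$. The adjoint of $\cD$ with respect to $dt\,dy$ is $-(\cD-\lambda')$, and $(\cD-\lambda')\partial_j=\partial_j\cD$. Hence $\cL_I$ is formally self-adjoint, and
\begin{equation}\label{divform}
\cL_I=\partial_\alpha\gamma_I^{\alpha\beta}\partial_\beta+c_I,\qquad\gamma_I=g_I^{\mu\nu}X_\mu\otimes X_\nu,\qquad c_I=\cL_I1.
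\end{equation}

To a smooth map $U=(U^0,\dots,U^D)$, with blocks of any size, we associate a vector, a function and a one-form:
\begin{equation}\label{FWE}
F=(\cL_IU^I)_{I=0}^D,\qquad W(U)=\tfrac16F\cdot U,\qquad E(U)=F\cdot dU-dW(U).
\end{equation}
If $F=\nabla V(U)$ with $V$ homogeneous of degree six, then $W(U)=V(U)$ and $E(U)=0$. Our task is to go in the other direction. We shall find $U$ with $E(U)=0$ and $W(U)>0$ and then read off $V$.

Two notions of nondegeneracy are needed. A map $U(t,y)$ is {\em free} if the fifteen vectors $U$, $\partial_\alpha U$, $\partial_\alpha\partial_\beta U$ $(\alpha\le\beta)$ are linearly independent at each point. Equivalently, the $2$-jets of its components span the space of all $2$-jets. It is a {\em projective embedding} if $U\ne0$ and $U/|U|$ is an injective immersion. Both properties persist when more components are adjoined. On the product of a compact interval with a closed ball or shell, both are stable under $C^2$ small perturbations.

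\section{The solution away from the core}

In this section we construct the first $66$ components of $u^0$. They will be the only nonzero components when $|y|\ge5$. They solve a fixed nonlinear wave equation with a source in $|y|\le1$, and the source will be absorbed into the potential later.

\subsection{The stationary profile}
Choose a basis $P_1,\dots,P_{21}$ of homogeneous harmonic polynomials of degrees $1$, $3$ and $5$, so that $P_j=y_j$ for $j\le3$ and $P_4,\dots,P_{10}$ are cubic with $\sum_{i=4}^{10}P_i^2=|y|^6$. The Kelvin transforms
$$K_i(y)=|y|^{-1}P_i(y/|y|^2)$$
are odd and harmonic for $y\neq0$. Fix a smooth radial $\chi$ that vanishes near the origin and equals one for $|y|\ge1$. Let $H(t,y)\in\R^{66}$ have the components $t^n\chi K_i$, $n=0,1,2$, followed by three zeros. Then
$$S=\Delta_yH$$
is smooth and vanishes for $|y|\ge1$.

We regard $\R^{66}$ as a coordinate subspace of $\R^{n_0}\subset\R^N$. For $u\in\R^N$, let $u_{(1)}\in\R^3$ denote the coordinates occupied by $\chi K_1,\chi K_2,\chi K_3$, let $u_{(3)}\in\R^7$ denote those occupied by $\chi K_4,\dots,\chi K_{10}$, and let $u_{(*)}\in\R^3$ denote those occupied by the zeros. Thus,
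\begin{equation}\label{Hsize}
H_{(1)}=y/|y|^3,\qquad|H_{(3)}|=|y|^{-4},\qquad|y|\ge1.
\end{equation}
For a small $\eta>0$, set
$$V_0(u)=\eta\bigl(|u|^6+|u_{(1)}|^4\,u_{(1)}\cdot u_{(*)}\bigr).$$
This is a homogeneous polynomial with $V_0\ge\eta|u|^6/2$, and $\nabla V_0$ maps $\R^{66}$ to itself. In this section, constants do not depend on $\eta$.

\begin{lemma}\label{static}
If $\eta$ is small, there is a smooth $Q:[-1,1]\times\R^3\to\R^{66}$ so that
\begin{equation}\label{Qeq}
\Delta_yQ=\nabla V_0(Q)+S
\end{equation}
and
\begin{equation}\label{Qest}
|\partial_t^k\nabla_y^l(Q-H)|\le C_{k,l}\,\eta\,\langle y\rangle^{-2-l}.
\end{equation}
Moreover, $Q$ is a free projective embedding on $[-1,1]\times\{1\le|y|\le7\}$.
\end{lemma}

\pf{Lemma \ref{static}} An odd function that is $O(\langle y\rangle^{-10})$ has mean zero, so its Newtonian potential is $O(\langle y\rangle^{-2})$. Hence $Q\mapsto\Delta^{-1}\nabla V_0(Q)$ is $\eta$ times a bounded quintic map on the space of odd continuous functions with the norm $\sup\langle y\rangle^2|Q|$. The contraction principle gives a solution of $Q=H+\Delta^{-1}\nabla V_0(Q)$ that depends smoothly on $t$ and satisfies \eqref{Qest} for $l=0$. The cases $l>0$ follow by applying interior elliptic estimates on balls of radius $\langle y\rangle/2$ to $\Delta(Q-H)=\nabla V_0(Q)$ and its $t$-derivatives.

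We claim that at each $y\ne0$ the $2$-jets of the $K_i$ span the nine dimensional space of jets with vanishing Laplacian. By the Kelvin transform and a rotation, it suffices to check this for the $P_i$ at a point $(0,0,r)$, $r\ne0$. Consider the zonal harmonics of degrees $1,3,5$, together with
$$y_j,\quad y_j(4y_3^2-y_1^2-y_2^2)\quad(j=1,2),\qquad y_1y_2y_3,\qquad(y_1^2-y_2^2)y_3.$$
Evaluate on these the functionals $(1,\partial_3,\partial_3^2)$, $(\partial_j,\partial_j\partial_3)$, $\partial_1\partial_2$ and $\partial_1^2-\partial_2^2$. The resulting matrix is block diagonal with invertible blocks, which proves the claim.

It follows that, for $|y|\ge1$, the $2$-jets in $(t,y)$ of the first $63$ components of $H$ span the hyperplane $\{\Delta_y=0\}$. By \eqref{Qeq} and \eqref{Qest}, $\eta^{-1}Q_{(*)}$ is bounded in $C^2$, and on the shell
$$\Delta_y(\eta^{-1}Q_{(*)})=y/|y|^{11}+O(\eta).$$
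These three components supply the missing direction, and so $Q$ is free there for small $\eta$.

Finally, $H$ and the $\partial_\alpha H$ are independent on the shell. The direction of $H$ determines $y$ by \eqref{Hsize}, and it then determines $t$ through the components $tK_j$. So $H$ is a projective embedding on the shell, and the same holds for $Q$ by \eqref{Qest}. \qed

\subsection{Pointwise estimates}
For $-1\le t<0$, let
$$\cK f(t,x)=\frac1{4\pi}\int_{|x-x'|<|t|}\frac{f(t+|x-x'|,x')}{|x-x'|}\,dx'.$$
This solves $(\partial_t^2-\Delta)\cK f=f$ backward in time from vanishing data at $t=0$. Set
$$m(t,x)=\lambda^{-1/2}\langle x/\lambda\rangle^{-2}.$$

\begin{lemma}\label{pointwise}
There is a constant $C$ so that, for every $\sigma\ge0$,
$$|f|\le\lambda^\sigma\bigl(1+|x|^{-7/4}+m^4\bigr)\quad\text{implies}\quad|\cK f|\le C\lambda^\sigma.$$
\end{lemma}

\pf{Lemma \ref{pointwise}} Since $\lambda$ is nonincreasing, we may take $\sigma=0$. Only the term $m^4$ needs attention. Write $t'=t+|x-x'|$. Where $|x'|\ge t'^2/2$, we have $m^4(t',x')\le C\lambda(t')^6|t'|^{-16}\le C$. Where $|x'|<t'^2/2$, the number $t_0=t+|x|$ satisfies $|t'-t_0|\le t'^2/2$. Then $t_0<0$ and $|1/t'-1/t_0|\le1$, so $\lambda(t')$ is comparable to $\lambda_0=\lambda(t_0)$, which does not depend on $x'$. This region contributes at most
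$$C\int\lambda_0^{-2}\langle x'/\lambda_0\rangle^{-8}\frac{dx'}{|x-x'|}\le C.\qed$$

\subsection{The exterior wave}
Put $\phi_1(t,x)=\lambda^{-1/2}Q(t,x/\lambda)$. We now correct $\phi_1$ to an exact solution.

\begin{proposition}\label{exterior}
If $\eta$ is small, there is a smooth $\phi:[-1,0)\times\R^3\to\R^{66}$ with
\begin{equation}\label{phieq}
(\Delta-\partial_t^2)\phi=\nabla V_0(\phi)+\lambda^{-5/2}S(t,x/\lambda)
\end{equation}
which vanishes for $|x|\ge|t|$ and satisfies
\begin{equation}\label{phiest}
|\phi-\phi_1|\le C\lambda.
\end{equation}
Moreover, if $\Phi(t,y)=\lambda^{1/2}\phi(t,\lambda y)$ for $t<0$ and $\Phi=Q$ for $t\ge0$, then $\Phi-Q$ is $\lambda$ times a flat function.
\end{proposition}

\pf{Proposition \ref{exterior}} By \eqref{Qeq}, $\phi=\phi_1+R$ solves \eqref{phieq} provided that
\begin{equation}\label{Req}
R=-\cK\bigl(\partial_t^2\phi_1+\mathcal N(R)\bigr),\qquad\mathcal N(R)=\nabla V_0(\phi_1+R)-\nabla V_0(\phi_1).
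\end{equation}
From \eqref{Qest} and the inequality $m\le\lambda^{5/4}|x|^{-7/4}$, we get
\begin{equation}\label{phi1}
|\partial_t^k\phi_1|\le C_k|t|^{-2k}m\le C_k'\lambda|x|^{-7/4}.
\end{equation}
Also,
$$|\mathcal N(R)-\mathcal N(\tilde R)|\le C\eta\bigl(m^4+|R|^4+|\tilde R|^4\bigr)|R-\tilde R|.$$
By Lemma \ref{pointwise}, the right side of \eqref{Req} is, for small $\eta$, a contraction on a ball of fixed radius in the norm $\sup\lambda^{-1}|R|$. This gives $R$ and \eqref{phiest}.

We next estimate time derivatives. Let $R^{(n)}$ be the Picard iterates with $R^{(0)}=0$, and set
$$\sigma_k=\tfrac34+2^{-k-2},\qquad a_{k,n}=\sup\lambda^{-\sigma_k}|\partial_t^kR^{(n)}|.$$
The operator $\partial_t$ commutes with $\cK$ here, since for $x'\ne0$ the sources vanish to infinite order at $t=0$ and their $t$-derivatives obey the bounds of Lemma \ref{pointwise}. Suppose that $a_{i,n}$ is bounded in $n$ for $i<k$. By the Leibniz rule, $\partial_t^k\mathcal N(R^{(n)})$ is $\nabla^2V_0(\phi_1+R^{(n)})\partial_t^kR^{(n)}$ plus products that contain at least one factor $\partial_t^iR^{(n)}$, always with $i<k$. These products are bounded by
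$$C_k|t|^{-2k}(1+m^4)\lambda^{\sigma_{k-1}}\le C_k'(1+m^4)\lambda^{\sigma_k}.$$
Thus $a_{k,n+1}\le C_k+C\eta\,a_{k,n}$, where $C$ does not depend on $k$. A single choice of $\eta$ therefore yields $|\partial_t^kR|\le C_k\lambda^{3/4}$ for every $k$.

For spatial derivatives, let $R_k(t,y)=(\partial_t^kR)(t,\lambda y)$. Then
$$\Delta_yR_k=\lambda^2R_{k+2}+\lambda^2\bigl(\partial_t^{k+2}\phi_1\bigr)(t,\lambda y)+\lambda^2\bigl(\partial_t^k\mathcal N(R)\bigr)(t,\lambda y).$$
The middle term and its $y$-derivatives are $O(\lambda^{3/2}|t|^{-2k-4})$. The last term is a polynomial in $R_0,\dots,R_k$ with no constant term, whose coefficients and their $y$-derivatives are $O(|t|^{-2k})$. Interior elliptic estimates and induction on $l$ give
$$\|R_k(t,\cd)\|_{C^l(\B_r)}\le C_{k,l,r}|t|^{-C_{k,l}}\lambda^{3/4}$$
for all $k,l,r$. As $\partial_tR_k=R_{k+1}-t^{-2}y^j\partial_jR_k$, it follows that $\phi$ is smooth and that $\lambda^{-1/2}R_0$ extends to a flat function. Since $\Phi-Q=\lambda\cdot\lambda^{-1/2}R_0$, the last assertion holds.

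It remains to check the support. If $|x|>|t|$, then $\cK f(t,x)$ involves only points with $|x'|>|t'|\ge\lambda(t')$. Near these points the source in \eqref{phieq} vanishes, and the extension of $\phi_1$ by zero to $t\ge0$ is smooth. So $\phi=-\cK\nabla V_0(\phi)$ on $\{|x|>|t|\}$. On this set $|\phi|\le C$, and hence $\sup|\phi|\le C\eta\sup|\phi|$. Therefore $\phi=0$ there. \qed

\medskip
We now fix $\eta$ so small that the above holds and that, by \eqref{Hsize} and \eqref{Qest},
\begin{equation}\label{ratio}
\begin{aligned}
&|Q_{(3)}|>\tfrac1{28}|Q_{(1)}|&&\text{for }2\le|y|\le5,\\
&|Q_{(3)}|\le\tfrac1{33}|Q_{(1)}|,\quad|Q|\le C|Q_{(1)}|&&\text{for }|y|\ge6.
\end{aligned}
\end{equation}
By \eqref{Qeq} and \eqref{phieq}, for both signs of $t$,
\begin{equation}\label{Phieq}
\cL_0\Phi=\nabla V_0(\Phi)+S.
\end{equation}

\section{The conservation laws}

From here on we work on $J\times\R^3$, where $J=[-T_0,T_0]$ and $T_0$ is small. All functions and tensors are smooth. We say that one of them is supported in $\B_r$ if it vanishes for $y$ outside of a compact subset of $\B_r$.

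\subsection{A linear formulation}
The {\em Gram data} of $U$ are the functions and symmetric tensors
$$M^I=|U^I|^2,\qquad G^I_{\alpha\beta}=\partial_\alpha U^I\cdot\partial_\beta U^I.$$
They add when components are adjoined to a block. By \eqref{divform},
\begin{align*}
\cL_IU^I\cdot U^I&=\tfrac12\partial_\alpha(\gamma_I^{\alpha\beta}\partial_\beta M^I)-\gamma_I^{\alpha\beta}G^I_{\alpha\beta}+c_IM^I,\\
\cL_IU^I\cdot\partial_\nu U^I&=\partial_\alpha(\gamma_I^{\alpha\beta}G^I_{\beta\nu})-\tfrac12\gamma_I^{\alpha\beta}\partial_\nu G^I_{\alpha\beta}+\tfrac12c_I\partial_\nu M^I.
\end{align*}
Thus $W(U)$ and $E(U)$ are given by linear differential operators acting on the Gram data. For a family $h=(h^I)$ of symmetric tensors, let $W[h]$ and $E[h]$ denote the values of these operators at $M^I=0$, $G^I=h^I$. With $\theta=\sum_I\gamma_I^{\alpha\beta}h^I_{\alpha\beta}$, we have $W[h]=-\theta/6$ and
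$$E_\nu[h]=\sum_I\Bigl(\partial_\alpha(\gamma_I^{\alpha\beta}h^I_{\beta\nu})+\tfrac12(\partial_\nu\gamma_I^{\alpha\beta})h^I_{\alpha\beta}\Bigr)-\tfrac13\partial_\nu\theta.$$
Introduce
\begin{equation}\label{ps}
p_\nu=\sum_Ig_I^{0\mu}h^I(X_\mu,\partial_\nu),\qquad s^j_\nu=\sum_I\gamma_I^{j\beta}h^I_{\beta\nu}.
\end{equation}
Then $\sum_I\gamma_I^{0\beta}h^I_{\beta\nu}=\lambda p_\nu$ and $\frac12\sum_I(\partial_\nu\gamma_I^{\alpha\beta})h^I_{\alpha\beta}=p_\alpha\partial_\nu X_0^\alpha$. Consequently,
\begin{equation}\label{laws}
\begin{aligned}
\theta&=\lambda p_0+s^j_j,\\
E_k[h]&=\lambda\partial_tp_k+\partial_js^j_k-\tfrac13\partial_k\theta,\\
E_0[h]&=\lambda\partial_tp_0+2\lambda'p_0-\lambda''y^kp_k+\partial_js^j_0-\tfrac13\partial_t\theta.
\end{aligned}
\end{equation}
At $t=0$, \eqref{ps} is the map of Lemma \ref{onto}. We take $T_0$ so small that \eqref{ps} has a pointwise linear right inverse which is smooth on $J\times\overline\B_3$. On that set, $p$ and $s$ can be prescribed at will.

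\subsection{The compatibility conditions}
We call a one-form $E$ with bounded support {\em balanced} if the four functions
$$\int E_k\,dy\quad(k=1,2,3),\qquad\int y^kE_k\,dy$$
belong to $\lambda\,C^\infty(J)$. These conditions come from the momentum and the virial identities. They are the reason that we chose $Q$ odd: the decay $|y|^{-2}$ is what made $\Phi-Q$ divisible by $\lambda$.

\begin{lemma}\label{balanced}
If $h$ and $\psi=(\psi^I)$ have bounded support, then $E[h]$ and $E(\psi)$ are balanced. If $\Phi$ is regarded as a map into the block $I=0$, then $E(\Phi)$ is balanced, and $E(\Phi)=0$, $W(\Phi)=V_0(\Phi)$ for $|y|\ge1$.
\end{lemma}

\pf{Lemma \ref{balanced}} By \eqref{laws}, the integrals for $E[h]$ are $\lambda\int\partial_tp_k\,dy$ and $\lambda\int(y^k\partial_tp_k+p_0)\,dy$.

By \eqref{FWE}, the integrals for $E(\psi)$ are the sums over $I$ of $\int\cL_I\psi^I\cdot\partial_k\psi^I\,dy$ and of $\int\cL_I\psi^I\cdot\Lambda\psi^I\,dy$. Since $\lambda'^2=\lambda\cdot t^{-4}\lambda$, \eqref{LI} shows that $\cL_I$ differs from
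$$B_I^{jk}\partial_j\partial_k-2\lambda'g_I^{0j}\partial_j\Lambda$$
by $\lambda$ times an operator with smooth coefficients. For a compactly supported $f$, we have $\int\partial_j\partial_kf\,\partial_lf=0$ and $\int\partial_j\Lambda f\,\Lambda f=0$. Furthermore,
$$-\int\Lambda f\,\partial_j\partial_kf=\int\partial_j\Lambda f\,\partial_kf=\int(\Lambda+1)\partial_jf\,\partial_kf.$$
The left side is symmetric in $j,k$. The right side is antisymmetric, because $\Lambda+1$ is skew-adjoint. So all three vanish, and $E(\psi)$ is balanced.

By \eqref{Phieq},
$$W(\Phi)=V_0(\Phi)+\tfrac16S\cdot\Phi,\qquad E(\Phi)=S\cdot d\Phi-\tfrac16d(S\cdot\Phi).$$
The integrals to be examined are thus $\int S\cdot\partial_k\Phi\,dy$ and $\int S\cdot\Lambda\Phi\,dy$. By Proposition \ref{exterior}, we may replace $\Phi$ by $Q$ in them. They then vanish, since $S=\Delta Q-\nabla V_0(Q)$ and since $\int(\frac12|\nabla_yQ|^2+V_0(Q))\,dy$ is invariant under translations and under the scaling generated by $\Lambda$. The integrations by parts are justified by \eqref{Qest}. \qed

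\subsection{Solving the linear equations}
Fix a radial $\omega\in C_0^\infty(\B_1)$ with integral one. We use the Poincar\'e lemma with compact supports in the following form (see, e.g., Bogovski\u\i\ \cite{B}). If $f$ is supported in $\B_r$, $r\ge1$, then
\begin{equation}\label{bog}
f=\dv Y+\omega\int f\,dy,
\end{equation}
where $Y$ is supported in $\B_r$. The field $Y$ is obtained by applying a fixed continuous linear operator at each time. In particular, it is smooth in $(t,y)$, and it is flat if $f$ is.

\begin{lemma}\label{solve}
If $E$ is balanced and supported in $\B_3$, then $E=E[h]$ for some $h$ supported in $\B_3$.
\end{lemma}

\pf{Lemma \ref{solve}} It suffices to find $p$ and $s$. Write $\int E_k\,dy=\lambda e_k$ and $\int y^kE_k\,dy=\lambda e_0$ with $e_\nu\in C^\infty(J)$, and set
$$p_k=\omega\int_0^te_k\,dt',\qquad p_0=\omega e_0.$$
Then $E'_k=E_k-\lambda\partial_tp_k+\frac13\lambda\partial_kp_0$ satisfies $\int E_k'\,dy=0$ and $\int y^kE'_k\,dy=0$. By \eqref{bog}, $E_k'=\partial_j\tau^j_k$ with $\int\tau^j_j\,dy=0$, and so $\tau^j_j=\dv Y$. After adding the divergence free tensor $\frac12(\partial_kY^j-\delta^j_k\dv Y)$, we may assume that $\tau$ is trace free.

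For any function $b(t)$, the choice $s^j_k=\tau^j_k+b\,\omega\,\delta^j_k$ now gives $E_k[h]=E_k$. The remaining equation has the form $\partial_js^j_0-b'\omega=f$, where $f$ is already determined. We take $b'=-\int f\,dy$ and use \eqref{bog} once more. \qed

\medskip
The next lemma uses only the block $I=0$. It allows us to move an error into the core.

\begin{lemma}\label{move}
If $E$ is supported in $\B_4$, there is an $h=(h^0,0,\dots,0)$ supported in $\B_4$ so that $E[h]=E$ for $|y|\ge2$.
\end{lemma}

\pf{Lemma \ref{move}} We first show that there is a symmetric, trace free $\tau_{jk}$, supported in $\B_4$ and flat if $E$ is flat, with
\begin{equation}\label{tau}
\partial_j\tau_{jk}=E_k\quad\text{for }|y|\ge1.
\end{equation}
The argument is classical (cf.\ Smith \cite{Sm}). For $\xi\in\mathbb C^3\backslash\{0\}$, the map $\tau\mapsto\tau\xi$ takes the symmetric, trace free matrices onto $\mathbb C^3$. Indeed, if $\zeta^T\tau\xi=0$ for all such $\tau$, then $\zeta\xi^T+\xi\zeta^T$ is a multiple of the identity of rank at most two, which forces $\zeta=0$. By the Nullstellensatz, the ideal generated by the $3\times3$ minors of this map contains all monomials in $\xi$ of some degree $n$. By Cramer's rule, every $n$-th order partial derivative of a vector field $f$ is therefore the divergence of a symmetric, trace free tensor whose entries are linear combinations of derivatives of $f$. On the other hand, $n$ applications of \eqref{bog} express $(E_k)$ as a sum of such derivatives, plus a field supported in $\B_1$. This proves \eqref{tau}.

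Choose also $Y$ with $\dv Y=E_0$ for $|y|\ge1$, and let $h^0_{jk}=\tau_{jk}$, $h^0_{j0}=Y^j$, $h^0_{00}=0$. By \eqref{laws}, $E[h]=E$ where $t\ge0$ and $|y|\ge1$. Multiply $E-E[h]$ by a cutoff that vanishes for $|y|\le1$ and equals one for $|y|\ge2$. The product is flat, and so we have reduced to the case that $E$ is flat.

In that case, put $\ell=\lambda'/\lambda=-t^{-2}$ for $t<0$. With $\tau$ as in \eqref{tau} and a flat $f$ to be chosen, let
$$h^0=(\tau_{jk}+f\delta_{jk})\,(dy^j+\ell y^jdt)\otimes(dy^k+\ell y^kdt).$$
This tensor is flat, and $h^0(X_0,\cd)=0$. Hence $p=0$, $s^j_\nu=h^0_{j\nu}$ and $\theta=3f$, so that
$$E_k[h]=\partial_j\tau_{jk},\qquad E_0[h]=\ell\,\partial_j(y^k\tau_{jk})+\ell\dv(yf)-\partial_tf.$$
We must solve $\partial_tf-\ell\dv(yf)=e$ for $|y|\ge2$, where $e=\ell\,\partial_j(y^k\tau_{jk})-E_0$ is flat and supported in $\B_4$. For $|y|\ge1$ a solution is
$$f(t,y)=-\int_t^0a^3e(t',ay)\,dt',\qquad a=\lambda(t)/\lambda(t')\ge1.$$
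Only $a\le4$ contributes, and $\partial_ta=\ell a$. So $f$ is flat on $|y|\ge1$, and it vanishes outside of any ball about the origin that contains the support of $e$. We finish by multiplying $f$ by a cutoff that vanishes for $|y|\le3/2$ and equals one for $|y|\ge2$. \qed

\subsection{A positive solution}
The tensors found so far have no sign, while Gram data must be positive. We shall correct this by adding a large positive solution of $E[h]=0$, and it is here that the negative pressure \eqref{H2} is essential. With $d=9-|y|^2$, let
$$\rho=(1+2d)e^{-1/d}\ \text{ in }\B_3,\qquad\rho=0\ \text{ elsewhere},\qquad\rho_1=-\frac{d^2}{2(1+2d)}.$$
Then $\sqrt\rho$ is smooth on $\R^3$, $\rho_1$ is smooth on $\overline\B_3$, and $\partial_j(\rho\rho_1)=y^j\rho$.

\begin{lemma}\label{positive}
If $T_0$ is small, there is a smooth $h_*=(h_*^I)$ on $J\times\overline\B_3$ with
$$E[\rho h_*]=0,\qquad W[\rho h_*]=\rho/2.$$
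Moreover, for each $I$ there are constant covectors $\xi^I_1,\dots,\xi^I_{10}\in\R^4$ so that the $\xi_i^I\otimes\xi_i^I$ form a basis of the symmetric tensors, and the coefficients of $h_*^I$ in this basis are positive on $J\times\overline\B_3$.
\end{lemma}

\pf{Lemma \ref{positive}} With $h_I$ as in \eqref{H2}, let $\bar h^I=dt\otimes dt+(h_I)_{jk}dy^j\otimes dy^k$. The squares of the ten covectors $e_\alpha$ and $e_\alpha+e_\beta$ $(\alpha<\beta)$ form a basis, and their sum is positive definite. As any two positive definite forms are equivalent, we may write $\bar h^I=\sum_i\xi^I_i\otimes\xi_i^I$, where the summands form a basis.

At $t=0$, the quantities \eqref{ps} for $\bar h$ are $p_0=0$, $s^j_0=0$, $s^j_k=-\delta^j_k$, and certain constants $p_k=\pi_k$. Using the right inverse of \eqref{ps}, choose $h_*$ so that $h_*=\bar h$ at $t=0$ and so that, on $J\times\overline\B_3$,
$$p_0=0,\qquad p_k=\pi_k,\qquad s^j_k=-\delta^j_k,\qquad s^j_0=\lambda''\rho_1\pi_j.$$
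The coefficients of $h_*^I$ are positive if $T_0$ is small. For $\rho h_*$, \eqref{laws} gives $\theta=-3\rho$, $E_k=-\partial_k\rho+\partial_k\rho=0$, and $E_0=\lambda''\pi_j(\partial_j(\rho\rho_1)-y^j\rho)=0$. \qed

\section{The solution in the core}

\subsection{Perturbing the Gram data}
The following is G\"unther's perturbation theorem \cite{Gu}, modified so that the length of the map is prescribed as well. Because of this modification, we include his argument.

\begin{lemma}\label{gunther}
Let $U$ be a smooth free map on an open set $\Omega\subset\R^4$, and let $\Omega'\subset\Omega$ be compact. There are constants $\varepsilon_0,C>0$ with the following property. If a smooth function $M$ and a smooth symmetric tensor $G$ are supported in $\Omega'$ and $\|(M,G)\|_{C^{2,1/2}}\le\varepsilon_0$, then there is a $v\in C_0^\infty(\Omega)$ with $\|v\|_{C^2}\le C\|(M,G)\|_{C^{2,1/2}}$ and
$$|U+v|^2=|U|^2+M,\qquad\partial_\alpha(U+v)\cdot\partial_\beta(U+v)=\partial_\alpha U\cdot\partial_\beta U+G_{\alpha\beta}.$$
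\end{lemma}

\pf{Lemma \ref{gunther}} In this proof $\Delta$ is the Laplacian of $\R^4$, and subscripts on $a$, $z$, $v$ and $U$ denote derivatives. Fix $a\in C_0^\infty(\Omega)$ with $a=1$ on $\Omega'$, and look for $v=a^2z$. By applying $1-\Delta$, one checks that $z_\alpha\cdot z_\beta=\partial_\alpha N_\beta+\partial_\beta N_\alpha+N_{\alpha\beta}$, where
\begin{align*}
N_\alpha&=-(1-\Delta)^{-1}(\Delta z\cdot z_\alpha),\\
N_{\alpha\beta}&=(1-\Delta)^{-1}\bigl(z_\alpha\cdot z_\beta+2\Delta z\cdot z_{\alpha\beta}-2z_{\alpha\nu}\cdot z_{\beta\nu}\bigr).
\end{align*}
It follows that $v_\alpha\cdot v_\beta=\partial_\alpha(a^2P_\beta)+\partial_\beta(a^2P_\alpha)+a^2P_{\alpha\beta}$, with
\begin{align*}
P_\alpha&=a^2N_\alpha+aa_\alpha|z|^2,\\
P_{\alpha\beta}&=a^2N_{\alpha\beta}-4a(a_\alpha N_\beta+a_\beta N_\alpha)-2(a_\alpha a_\beta+aa_{\alpha\beta})|z|^2.
\end{align*}
We also have
$$U_\alpha\cdot v_\beta+U_\beta\cdot v_\alpha=\partial_\beta(U_\alpha\cdot v)+\partial_\alpha(U_\beta\cdot v)-2U_{\alpha\beta}\cdot v.$$
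Thus it suffices to solve
$$2U\cdot z=M-a^2|z|^2,\qquad U_\alpha\cdot z=-P_\alpha,\qquad2U_{\alpha\beta}\cdot z=P_{\alpha\beta}-G_{\alpha\beta}.$$

The right sides are supported in $\operatorname{supp}a$. Since $U$ is free, there are smooth vectors dual to $U,U_\alpha,U_{\alpha\beta}$. Using them, we see that these equations follow from one of the form
$$z=z_0+\mathcal P(z,z),$$
where $z_0$ is linear in $(M,G)$. By the Schauder estimates, the symmetric bilinear map $\mathcal P$ is bounded on $C^{2,1/2}(\R^4)$. So the Picard iterates converge in this space if $\varepsilon_0$ is small. They are smooth and supported in $\operatorname{supp}a$.

If $\partial^k$ is a derivative of order $k\ge1$, then $\partial^k\mathcal P(z,z)-2\mathcal P(z,\partial^kz)$ is bounded in $C^{2,1/2}$ by $C_k\|z\|_{C^{k+1,1/2}}^2$. For each iterate $z$, the operator $2\mathcal P(z,\cd)$ has norm at most $1/2$. By induction on $k$, the iterates are bounded in every $C^{k+2,1/2}$, and hence the limit is smooth. \qed

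\subsection{Construction of the profile}
Let $\psi_r(t,y)\in\R^{15}$ consist of the monomials of degree at most two in $(t,y)$, multiplied by $e^{-1/(r^2-|y|^2)}$ in $\B_r$ and by zero elsewhere. It is a free projective embedding where $|y|<r$.

We split $\R^{n_0}=\R^{66}\times\R^{15}\times\R^{20}$, and $\R^{n_I}=\R^{15}\times\R^{20}$ for $I\ge1$. Define a closed cone by
$$\cC=\bigl\{u\in\R^N\,:\,\text{the $\R^{15}$ part of $u^0$ vanishes and }|u_{(3)}|\le\tfrac1{30}|u_{(1)}|\bigr\}.$$
It will separate the values taken in the core from those taken far away.

\begin{proposition}\label{core}
If $T_0$ is small and $J_0=[-T_0/2,T_0/2]$, there is a smooth $U:J_0\times\R^3\to\R^N$ so that
\begin{enumerate}
\item[$(i.)$] $U=(\Phi,0)$ for $|y|\ge5$;
\item[$(ii.)$] $E(U)=0$ and $W(U)>0$ on $J_0\times\overline\B_7$;
\item[$(iii.)$] $U$ is a projective embedding on $J_0\times\overline\B_7$;
\item[$(iv.)$] $U\notin\cC$ on $J_0\times\overline\B_5$.
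\end{enumerate}
\end{proposition}

\pf{Proposition \ref{core}} Fix $T_0$ so small that the results of Section 4 hold, that $\Phi$ is a free projective embedding on $J\times\{1\le|y|\le7\}$, and that $\Phi$ satisfies the first line of \eqref{ratio} on $J$. This is possible as $\Phi-Q$ is flat. We start from
$$U_1^0=(\Phi,\psi_2),\qquad U_1^I=\varepsilon\psi_{7/2},\quad I\ge1.$$
Since $\psi_2$ is nonzero exactly where $|y|<2$, the map $U_1^0$ is a free projective embedding on $J\times\overline\B_7$. On $J\times\overline\B_5$ it violates the conditions that define $\cC$. Hence there is an $\varepsilon_1>0$ so that $(iii.)$ and $(iv.)$ hold for any $U$ whose first $81$ components are within $\varepsilon_1$ of $U_1^0$ in $C^2$.

We first choose the Gram data. Let $\Psi=(0,\psi_{7/2},\dots,\psi_{7/2})$. Lemma \ref{move} gives $h_1=(h_1^0,0,\dots,0)$, supported in $\B_4$ and independent of $\varepsilon$, with $E[h_1]=-E(\Psi)$ for $|y|\ge2$. By Lemma \ref{balanced},
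$$W(U_1)+\varepsilon^2W[h_1]=V_0(\Phi)+O(\varepsilon^2),\qquad2\le|y|\le7.$$
Let $\zeta(t)$ be a cutoff that is supported in the interior $J^\circ$ of $J$ and equals one near $J_0$. We fix $\varepsilon>0$ so small that the last expression is positive and that
\begin{equation}\label{eps}
\|\varepsilon^2\zeta h_1^0\|_{C^{2,1/2}}\le\tfrac12\min(\varepsilon_0,\varepsilon_1/C).
\end{equation}
Here $\varepsilon_0$ and $C$ are the constants of Lemma \ref{gunther} for $U_1^0$, with $\Omega=J^\circ\times\B_5$ and $\Omega'=\operatorname{supp}\zeta\times\overline\B_4$. They do not depend on $\varepsilon$.

The form $E(U_1)+\varepsilon^2E[h_1]$ vanishes for $|y|\ge2$, and it is balanced by Lemma \ref{balanced}. By Lemma \ref{solve}, it equals $-E[h_2]$ for some $h_2$ supported in $\B_3$. For a large constant $K$, set
$$h=\varepsilon^2h_1+h_2+K\rho h_*.$$
Lemma \ref{positive} then gives
\begin{equation}\label{target}
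E(U_1)+E[h]=0,\qquad W(U_1)+W[h]>0\quad\text{on }J\times\overline\B_7.
\end{equation}
Indeed, the term $K\rho/2$ dominates on $\overline\B_2$ and on the support of $h_2$, and elsewhere the positivity follows from the choice of $\varepsilon$. We fix $K$ so large that, in addition, $h_*^I+h_2^I/(K\rho)$ has positive coefficients in the basis of Lemma \ref{positive}. Then
$$h_2^I+K\rho h_*^I=\sum_{i=1}^{10}(b_i^I)^2\,\xi_i^I\otimes\xi_i^I,$$
where the $b_i^I$ are smooth on $J\times\R^3$ and vanish for $|y|\ge3$.

It remains to realize these data. Following Nash, for a large frequency $L$ we let $Z^I\in\R^{20}$ have the components
$$L^{-1}b_i^I\cos\bigl(L\,\xi_i^I\cdot(t,y)\bigr),\qquad L^{-1}b_i^I\sin\bigl(L\,\xi_i^I\cdot(t,y)\bigr).$$
The Gram data of $Z^I$ are $(0,h_2^I+K\rho h_*^I)+L^{-2}(\hat M^I,\hat G^I)$, where
$$\hat M^I=\sum_i(b_i^I)^2,\qquad\hat G^I=\sum_idb_i^I\otimes db_i^I$$
do not depend on $L$. If $L$ is large, \eqref{eps} allows us to apply Lemma \ref{gunther} to $U_1^0$ with
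$$(M,G)=\zeta\cdot\bigl(-L^{-2}\hat M^0,\ \varepsilon^2h_1^0-L^{-2}\hat G^0\bigr).$$
This gives $v^0$, supported in $\B_5$, with $\|v^0\|_{C^2}\le\varepsilon_1$. For $I\ge1$ and $L$ large, we also apply the lemma to $U_1^I$, with $\Omega=J^\circ\times\B_{7/2}$, $\Omega'=\operatorname{supp}\zeta\times\overline\B_3$ and $(M,G)=-L^{-2}\zeta\cdot(\hat M^I,\hat G^I)$. This gives $v^I$.

Set $U^I=(U_1^I+v^I,Z^I)$ for $I=0,\dots,D$. For $t$ near $J_0$, the Gram data of $U$ are exactly those of $U_1$ plus $(0,h)$. So $(ii.)$ follows from \eqref{target}. The other three properties hold by construction. \qed

\section{Proof of Theorem \ref{thm2}}

\subsection{Construction of the potential}
This step is an adaptation of \cite[Section 3]{T}. Let $U$ be as in Proposition \ref{core}, and let $F$ and $W=W(U)$ be as in \eqref{FWE}. By $(iii.)$,
$$\Sigma=\{rU(t,y)\,:\,r>0,\ |t|<T_0/2,\ |y|<7\}$$
is an embedded conic submanifold of $\R^N\backslash\{0\}$ with coordinates $(r,t,y)$. On $\Sigma$, define
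$$W_1=r^6\bigl(W-V_0(U)\bigr),\qquad F_1=r^5\bigl(F-\nabla V_0(U)\bigr).$$
Since $F\cdot U=6W$ and $E(U)=0$, we have
\begin{equation}\label{legendre}
F_1\cdot d(rU)=dW_1.
\end{equation}
By $(i.)$ and \eqref{Phieq}, both $W_1$ and $F_1$ vanish where $|y|\ge5$.

A tubular neighborhood in the unit sphere gives a conic neighborhood of $\Sigma$ and a smooth retraction $\pi$ of it onto $\Sigma$ that commutes with dilations. On this neighborhood, put
$$V_1(u)=W_1(\pi u)+F_1(\pi u)\cdot(u-\pi u).$$
This function is homogeneous of degree six. By \eqref{legendre}, $V_1=W_1$ and $\nabla V_1=F_1$ on $\Sigma$. In particular, $V_0+V_1=r^6W>0$ there.

Let $\Sigma_0$ be the part of $\Sigma$ where $|t|\le T_0/4$ and $|y|\le5$. Its intersection with the unit sphere is compact, and it is disjoint from $\cC$ by $(iv.)$. Choose a smooth $0\le\chi_1\le1$, homogeneous of degree zero, that equals one near $\Sigma_0$. We can arrange that its support in $\R^N\backslash\{0\}$ misses $\cC$ and lies in the set where $V_1$ is defined and $V_0+V_1>0$. Then
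$$V_\infty=V_0+\chi_1V_1$$
is smooth, positive and homogeneous of degree six on $\R^N\backslash\{0\}$. For $|t|\le T_0/4$ and $r>0$, it has these properties:
\begin{enumerate}
\item[(a)] $\nabla V_\infty(rU)=r^5F$ if $|y|\le5$;
\item[(b)] $V_\infty-V_0$ and its gradient vanish at $rU$ if $5\le|y|\le6$, and they vanish on $\cC$.
\end{enumerate}

To make the potential smooth at the origin, let
$$V(u)=V_0(u)+\beta(|u|)\bigl(V_\infty(u)-V_0(u)\bigr),$$
where $0\le\beta\le1$ is smooth, $\beta(r)=1$ for $r\ge1$, and $\beta(r)=0$ for $r\le r_*$. We have
$$u\cdot\nabla V=6V+|u|\beta'(|u|)(V_\infty-V_0),\qquad V\ge\min(V_0,V_\infty).$$
By taking $r_*>0$ small, we can make $\sup|r\beta'(r)|$ as small as we like. Hence $V$ satisfies \eqref{pot}.

\subsection{The blow-up solution}
Define $u$ by \eqref{ansatz} for $-T_1\le t<0$. We check that \eqref{restsys} holds if $T_1\le T_0/4$ is small.

Where $|y|\le5$, $|U|$ is bounded below, so $|u|>1$. By (a), $\nabla V(u)=\lambda^{-5/2}F$, which is the desired equation.

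Where $|y|\ge5$, we have $u=(\phi,0)$, and by \eqref{phieq} this solves the equation with the potential $V_0$. So we need $\nabla V(u)=\nabla V_0(u)$. For $5\le|y|\le6$ this follows from (b). For $|y|\ge6$ it is clear if $|u|<r_*$. If instead $|u|\ge r_*$, then \eqref{phiest} and the second line of \eqref{ratio} show that $u\in\cC$ once $\lambda(-T_1)$ is small compared to $r_*$. Thus (b) applies again.

If $T_1$ is small, then $5\lambda(t)<|t|$, and so $u=0$ for $|x|\ge|t|$ by Proposition \ref{exterior}. We set $u=0$ everywhere outside of the cone $\{|x|\le-t\}$, which is the backward light cone of $\Box_0$. In this cone, \eqref{rest} gives
$$(\kappa+|w|)\,t\le\tilde t\le(\kappa-|w|)\,t.$$
Therefore $u$ is a smooth solution of \eqref{system} on $\{-T\le\tilde t<0\}$ if $0<T<(\kappa-|w|)T_1$.

Let $\cQ=U(0,\cd)$ and $\mu=e^{\kappa/\tilde t}$. At the point $\tilde x=w\tilde t+\mu y$, we have $x=\mu y$ and $t=(\tilde t-\mu\,w\cdot y)/\kappa$. For bounded $y$, it follows that $1/t-\kappa/\tilde t=O(\mu/\tilde t^{\,2})$, and so $\lambda(t)/\mu\to1$ as $\tilde t\to0^-$. Since $U$ is continuous at $t=0$, this proves \eqref{bubble}.

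\subsection{The traveling wave}
By Proposition \ref{core}, $\cQ(0)\ne0$ and $\cQ=(Q(0,\cd),0)$ for $|y|\ge5$. The stated decay thus follows from \eqref{Qest}. At $t=0$ we have $F^I=B_I^{jk}\partial_j\partial_k\cQ^I$.

Let $\mu>0$ be so small that $\mu^{-1/2}|\cQ|>1$ on $\overline\B_5$. By (a), the time independent function $\mu^{-1/2}\cQ(x/\mu)$ solves \eqref{restsys} for $|x|\le5\mu$. For $|x|\ge5\mu$ it does so by \eqref{Qeq} and (b), since \eqref{ratio} shows that $\cQ(y)\in\cC$ for $|y|\ge6$. As $x=\tilde x-w\tilde t$, this is the traveling wave in part $(i.)$ of the theorem. Theorem \ref{thm2}, and with it Theorem \ref{thm1}, is proved. \qed

\begin{thebibliography}{99}

\bibitem{A} J. Anderson: {\em Global stability for a nonlinear system of anisotropic wave equations}, arXiv:2104.11001.

\bibitem{B} M. E. Bogovski\u\i: {\em Solution of the first boundary value problem for an equation of continuity of an incompressible medium}, Dokl. Akad. Nauk SSSR {\bf 248} (1979), 1037--1040.

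\bibitem{BLP} N. Burq, G. Lebeau, and F. Planchon: {\em Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. {\bf 21} (2008), 831--845.

\bibitem{CIP} M. Cadiot, A. D. Ionescu, and S. Palasek: {\em Finite-time blow-up for the real-valued defocusing energy-supercritical NLW}, arXiv:2610.06678.

\bibitem{Gr} M. G. Grillakis: {\em Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. {\bf 132} (1990), 485--509.

\bibitem{Gu} M. G\"unther: {\em Isometric embeddings of Riemannian manifolds}, Proceedings of the International Congress of Mathematicians (Kyoto, 1990), 1137--1143.

\bibitem{IM} S. Ibrahim and M. Majdoub: {\em Solutions globales de l'\'equation des ondes semi-lin\'eaire critique \`a coefficients variables}, Bull. Soc. Math. France {\bf 131} (2003), 1--22.

\bibitem{KW} S. Klainerman and X. Wang: {\em Decay estimates of wave equations in un-isotropic media}, arXiv:2508.12049.

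\bibitem{KST} J. Krieger, W. Schlag, and D. Tataru: {\em Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. {\bf 147} (2009), 1--53.

\bibitem{KY} K. Kubota and K. Yokoyama: {\em Global existence of classical solutions to systems of nonlinear wave equations with different speeds of propagation}, Japan. J. Math. {\bf 27} (2001), 113--202.

\bibitem{MNS} J. Metcalfe, M. Nakamura, and C. D. Sogge: {\em Global existence of quasilinear, nonrelativistic wave equations satisfying the null condition}, Japan. J. Math. {\bf 31} (2005), 391--472.

\bibitem{N} J. Nash: {\em The imbedding problem for Riemannian manifolds}, Ann. of Math. {\bf 63} (1956), 20--63.

\bibitem{SWZ} F. Shao, D. Wei, and Z. Zhang: {\em On blow-up for the supercritical defocusing nonlinear scalar wave equation}, arXiv:2610.19757.

\bibitem{SS} J. Shatah and M. Struwe: {\em Regularity results for nonlinear wave equations}, Ann. of Math. {\bf 138} (1993), 503--518.

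\bibitem{ST} T. C. Sideris and S.-Y. Tu: {\em Global existence for systems of nonlinear wave equations in 3D with multiple speeds}, SIAM J. Math. Anal. {\bf 33} (2001), 477--488.

\bibitem{SmS} H. F. Smith and C. D. Sogge: {\em On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. {\bf 8} (1995), 879--916.

\bibitem{Sm} K. T. Smith: {\em Formulas to represent functions by their derivatives}, Math. Ann. {\bf 188} (1970), 53--77.

\bibitem{St} M. Struwe: {\em Globally regular solutions to the $u^5$ Klein-Gordon equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. {\bf 15} (1988), 495--513.

\bibitem{T} T. Tao: {\em Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE {\bf 9} (2016), 1999--2030.

\bibitem{ZL} Y. Zhou and N.-A. Lai: {\em Global existence of critical nonlinear wave equation with time dependent variable coefficients}, arXiv:1003.1818.

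\end{thebibliography}

\end{document}
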